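\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Gcal{\mathcal{G}}
\def\Ocal{\mathcal{O}}
\def\afr{\mathfrak{a}}
\def\bfr{\mathfrak{b}}
\def\gfr{\mathfrak{g}}
\def\hfr{\mathfrak{h}}
\def\mfr{\mathfrak{m}}
\def\nfr{\mathfrak{n}}
\def\pfr{\mathfrak{p}}
\def\rfr{\mathfrak{r}}
\def\sfr{\mathfrak{s}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
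\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}

\title{Reductive Geometric Structures on Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the holomorphic filtered $G$-structures with reductive structure group on Fano manifolds, with no restriction on the symbol, the group or the Picard number. Each of them is a product of standard structures on rational homogeneous spaces, contact structures on adjoint varieties, and trivial structures on arbitrary Fano manifolds. The key step holds on every compact complex $n$-fold with $c_1^n\neq0$: the symbol and the structure algebra must be the nilradical and the Levi factor of a parabolic subalgebra. We also prove a slope inequality for possibly singular distributions on Fano manifolds. Among stable distributions, equality occurs only on rational homogeneous spaces of Picard number one.
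\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a complex semisimple Lie group and $P$ a parabolic subgroup. The rational homogeneous space $S/P$ has a smallest invariant distribution $D$ whose iterated Lie brackets span the tangent bundle. These brackets filter the tangent bundle, and the structure group of the associated graded bundle reduces to the Levi factor of $P$. On a Hermitian symmetric space this is a reduction of the frame bundle. On an adjoint variety, $D$ is the contact distribution.

The same kind of object makes sense on any complex manifold $X$. By a \emph{reductive structure} we mean a bracket generating subbundle $D\subset TX$ whose graded tangent spaces are all isomorphic to one nilpotent Lie algebra $\mfr$, the \emph{symbol}, together with a reduction of the graded frame bundle to a reductive group $G_0\subset\Aut(\mfr)$. Every $n$-fold has the \emph{trivial} structure $D=TX$, $G_0=GL_n$. One would like to know which other structures a Fano manifold can carry, and whether they force homogeneity. Several cases have been settled.
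\begin{itemize}
\item Suppose that $D=TX$ and that $G_0\neq GL_n$ is connected and acts irreducibly. Hwang and Mok \cite{HM} proved that a uniruled projective manifold with such a structure is Hermitian symmetric.
\item Structures modelled on an adjoint variety, with the Levi factor as structure group, were treated by Hong \cite{Hong}. Biswas and McKay \cite{BM} showed that a rationally connected manifold with a holomorphic Cartan geometry is the homogeneous model. This covers all parabolic geometries.
\item For a contact structure the question is the LeBrun--Salamon conjecture, which is the background of Kwon's study of conics in adjoint varieties \cite{Kwon}. It was solved in 2026 by OpenAI \cite{OAI1} and by Hu, Liu and Wan \cite{HLW1,HLW2}, using twistor conics. See Fu's account \cite{Fu}.
\item For $D=TX$ and $G_0=GL_a\times GL_b$ the question is Beauville's problem on split tangent bundles \cite{Bea}. On rationally connected manifolds it is solved by \cite{Hor1} and \cite{OAI2}. See also \cite{Hor2}.
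\end{itemize}
Each of these results prescribes the local model, or assumes that the symbol is abelian and the group irreducible. In general the symbol is an arbitrary graded nilpotent Lie algebra generated in degree $-1$, and such algebras occur in continuous families. We settle the general problem.

\begin{maintheorem*}[Theorems \ref{main: type}, \ref{main: product}]
Every reductive structure on a Fano manifold is a product of structures of the following three kinds:
\begin{enumerate}
\item the standard structure on a rational homogeneous space $S/P$ with $S$ simple;
\item the contact structure on an adjoint variety;
\item the trivial structure on a Fano manifold.
\end{enumerate}
In particular, a Fano manifold of Picard number one with a nontrivial reductive structure is rational homogeneous.
\end{maintheorem*}

This plays the role, for Fano manifolds, of Berger's list together with the de Rham decomposition. No integrability or flatness is assumed. Reductivity cannot be dropped (Example \ref{ex: nonreductive}).

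Our second result allows singularities and makes no assumption on the symbol. Suppose that a distribution $D$ on a Fano manifold is bracket generating, and that brackets of length $i$ add $r_i$ to its generic rank. Then
\[
\Big(\sum_i i\,r_i\Big)\cdot\mu_{\min}(D)\le\deg(-K_X).
\]
If $D\neq TX$ is stable, equality holds exactly for the standard distributions on rational homogeneous spaces of Picard number one (Theorem \ref{main: inequality}).

The proof of Main Theorem has three steps. First, we attach to $(\mfr,G_0)$ a trace pairing between $\mfr_{-1}$ and the first Tanaka prolongation, and show that it has no kernel in $\mfr_{-1}$ when $c_1(X)^n\neq0$. This is an Atiyah class argument in the tradition of Bott \cite{Bott}, Kobayashi--Ochiai \cite{KO} and Beauville \cite{Bea}. Second, we show that this single linear condition forces $(\mfr,G_0)$ to come from a parabolic subalgebra. Third, we split the manifold. The structure may be of infinite type, so it need not have a Cartan connection. We adapt Tanaka's normalization \cite{Tan2} to construct a connection for one simple factor at a time, together with a complement to the fibers of its developing map. The connection is flat because $X$ has enough rational curves, as in \cite{HM,BM}.

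Two theorems from 2026 preprints are used without being reproved. The solution of the LeBrun--Salamon conjecture identifies the contact factors. The theorem on split tangent bundles separates the abelian and contact summands from one another. Theorem \ref{main: type} depends on neither.

Section \ref{sec: prelim} collects definitions and the results that we quote, and Section \ref{sec: types} states the main theorems. Section \ref{sec: symbol} determines the possible symbols and structure groups. Section \ref{sec: proof} proves the product decomposition, and Section \ref{sec: appl} draws consequences. Singular distributions are treated in Section \ref{sec: stable}.

\section{Preliminaries}\label{sec: prelim}

We work over $\CC$. Manifolds are connected, and all bundles, forms and connections are holomorphic unless otherwise stated.

\subsection{Lie Theory}

A \emph{reductive pair} $(\mfr,\gfr_0)$ consists of
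\begin{itemize}
\item a finite-dimensional graded Lie algebra $\mfr=\mfr_{-1}\oplus\dots\oplus\mfr_{-k}$ generated by $V:=\mfr_{-1}$, and
\item the Lie algebra $\gfr_0$ of a connected reductive algebraic subgroup $G_0$ of the group $\Aut(\mfr)$ of graded automorphisms.
\end{itemize}
The largest $k$ with $\mfr_{-k}\neq0$ is the \emph{depth}. Note that $G_0$ acts faithfully on $V$. Direct sums of pairs are defined in the obvious way.

For a graded $\mfr$-module $M$, put $C^q(\mfr,M)=\Hom(\bigwedge^q\mfr,M)$. A cochain has \emph{homogeneity} $\ell$ if it raises degrees by $\ell$, and $\varphi_\ell$ denotes the component of homogeneity $\ell$ of $\varphi$. The differential is given in low degrees by
\[
\partial Z(a)=[a,Z],\qquad \partial\varphi(a,b)=[a,\varphi b]-[b,\varphi a]-\varphi[a,b].
\]

The \emph{prolongation} of the pair \cite{Tan1} is the graded Lie algebra $\gfr=\mfr\oplus\gfr_0\oplus\gfr_1\oplus\cdots$, where $\gfr_\ell$ $(\ell\ge1)$ is defined inductively as the space of $1$-cocycles of homogeneity $\ell$ on $\mfr$ with values in $\bigoplus_{i<\ell}\gfr_i$. The bracket of $\xi\in\gfr_\ell$ with $a\in\mfr$ is $\xi(a)$. An element of nonnegative degree which commutes with $V$ is zero. In particular $\gfr_1=0$ implies $\gfr_\ell=0$ for all $\ell\geq1$. The pair is of \emph{finite type} if $\dim\gfr<\infty$.

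\begin{theorem}\label{thm: rank one}
\begin{enumerate}
\item \textup{(Tanaka and Spencer; \cite[\S11]{Tan1}, see also \cite{DR})} If $(\mfr,\gfr_0)$ is of infinite type, then some element of $\gfr_0$ has rank one on $V$ and vanishes on $\mfr_{-i}$ for all $i\ge2$.
\item \textup{(Cartan; see \cite{GQS})} An irreducible semisimple subalgebra of $\mathfrak{gl}(W)$ containing an element of rank one is $\mathfrak{sl}(W)$ or $\mathfrak{sp}(W)$.
\end{enumerate}
\end{theorem}

Let $\sfr=\bigoplus_{|i|\le k}\sfr_i$ be a graded simple Lie algebra of depth $k\geq1$ such that $\sfr_-:=\bigoplus_{i<0}\sfr_i$ is generated by $\sfr_{-1}$. Let $S$ be its adjoint group, and $P=S_0\ltimes P_+$ the parabolic subgroup with Lie algebra $\pfr=\bigoplus_{i\ge0}\sfr_i$. We identify $\sfr_-$ with $\sfr/\pfr$. The centralizer of $\sfr_-$ in $\sfr$ is $\sfr_{-k}$.

\begin{theorem}[Kostant \cite{Kos}; see {\cite[\S3.3]{CS}}]\label{thm: Kostant}
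Let $M$ be $\sfr$ or a graded trivial module. There are $P$-equivariant maps $\partial^*:C^q(\sfr_-,M)\to C^{q-1}(\sfr_-,M)$ preserving homogeneity such that $C^q(\sfr_-,M)=\im\partial\oplus\ker\partial^*$.
\end{theorem}

\subsection{Reductive Structures and Their Gauges}

Let $D\subset TX$ be a subbundle. Put $T^{-1}=D$, $T^{-i-1}=T^{-i}+[D,T^{-i}]$, and $T^i=0$ for $i\ge0$. Suppose that all $T^{-i}$ are subbundles and that $T^{-k}=TX$. Then the Lie bracket makes $\gr TX=\bigoplus T^{-i}/T^{-i+1}$ a bundle of graded Lie algebras.

\begin{defn}
A \emph{reductive structure of type $(\mfr,\gfr_0)$} on $X$ is such a subbundle $D$, with $\gr T_xX\simeq\mfr$ for all $x$, together with a principal $G_0$-subbundle $\Gcal_0$ of the bundle of graded isomorphisms $\mfr\to\gr T_xX$.
\end{defn}

On a simply connected manifold, such as a Fano manifold, it is no restriction to take $G_0$ connected.

Let $\hfr$ be a finite-dimensional graded Lie algebra whose negative part is $\mfr$, and write $\hfr^j=\bigoplus_{i\ge j}\hfr_i$. Let $u$ be a local section of $\Gcal_0$. An \emph{$\hfr$-gauge for $u$} is an $\hfr$-valued $1$-form $\omega$ such that $\omega(T^{-i})\subset\hfr^{-i}$ for $i\geq1$ and the induced map $\gr TX\to\mfr$ is $u^{-1}$. Gauges exist locally. The $\mfr$-component $\theta$ of a gauge is a coframe. The \emph{curvature} of $\omega$ is
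\[
K=d\omega+\tfrac12[\omega,\omega],\qquad \kappa(a,b)=K(\theta^{-1}a,\theta^{-1}b),
\]
so that $\kappa$ is a function with values in $C^2(\mfr,\hfr)$. The other gauges for $u$ are the forms $\omega+\varphi\circ\theta$, where $\varphi$ is a function with values in $C^1(\mfr,\hfr)$ of homogeneity $\ge1$. The following lemma is standard.

\begin{lemma}\label{lem: variation}
The function $\kappa$ has homogeneity $\ge1$. If $\omega'=\omega+\varphi\circ\theta$ and $\varphi$ has homogeneity $\ge\ell\ge1$, then $\kappa'-\kappa-\partial\varphi_\ell$ has homogeneity $\ge\ell+1$.
\end{lemma}

\begin{proof}
Let $a\in\mfr_{-i}$, $b\in\mfr_{-j}$, $A=\theta^{-1}a$ and $B=\theta^{-1}b$. Modulo $\hfr^{-i-j+1}$, the derivatives $A\omega(B)$ and $B\omega(A)$ vanish, while $\omega([A,B])$ and $[\omega(A),\omega(B)]$ are both equal to $[a,b]$. This proves the first statement.

For $\alpha=\varphi\circ\theta$, the difference $(K'-K)(A,B)$ is
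\[
A\alpha(B)-B\alpha(A)+[\alpha(A),\alpha(B)]-\alpha([A,B])+[\omega(A),\alpha(B)]+[\alpha(A),\omega(B)].
\]
Modulo $\hfr^{\ell-i-j+1}$, the first three terms vanish and the last three add up to $\partial\varphi_\ell(a,b)$. Finally, $\theta'^{-1}a-A\in T^{\ell-i}$ and $\theta'^{-1}b-B\in T^{\ell-j}$. By the first statement, replacing $A,B$ by $\theta'^{-1}a,\theta'^{-1}b$ changes $K'(A,B)$ only by an element of $\hfr^{\ell-i-j+1}$.
\end{proof}

\subsection{Rationally Connected Manifolds}

A projective rationally connected manifold $X$ is simply connected. If $Z\subset X$ is closed of codimension $\ge2$, then $X\setminus Z$ is simply connected as well, and a dense subset of it is covered by rational curves in $X\setminus Z$ on which $TX$ is ample \cite[II.3 and IV.3]{Kol}. Fano manifolds are rationally connected.

\begin{lemma}\label{lem: flat}
Every connection on a principal bundle over $X\setminus Z$ is flat.
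\end{lemma}

\begin{proof}
Pull back to one of these rational curves. The adjoint bundle becomes trivial, since it has a connection. The bundle $\Omega^2_X$ becomes a sum of line bundles of negative degree. Hence the curvature vanishes at every point of the curve.
\end{proof}

We quote the following two theorems.

\begin{theorem}\label{thm: contact}
Let $X$ be a projective contact manifold of dimension $\ge3$.
\begin{enumerate}
\item \textup{(\cite{KPSW,Dem})} Either $X$ is Fano, or $X\simeq\PP(T^*Y)$ for a projective manifold $Y$.
\item \textup{(\cite{OAI1}; see also \cite{HLW2,Fu})} If $X$ is Fano, it is isomorphic as a contact manifold to the adjoint variety of a simple Lie algebra.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{OAI2,Hor1}]\label{thm: split}
Let $X$ be a projective rationally connected manifold with $TX=T_1\oplus T_2$. Then $X\simeq X_1\times X_2$ in such a way that $T_a$ is the pullback of $TX_a$ for $a=1,2$.
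\end{theorem}

\section{Types of Reductive Structures}\label{sec: types}

\begin{defn}
The following reductive pairs are called \emph{elementary}.
\begin{itemize}
\item[(H)] $(\sfr_-,\sfr_0)$, where $\sfr$ is a graded simple Lie algebra which is the prolongation of this pair.
\item[(C)] The Heisenberg algebra of dimension $2r+1\ge3$, with $\gfr_0=\mathfrak{csp}_{2r}$.
\item[(G)] The abelian algebra $\CC^r$, with $\gfr_0=\mathfrak{gl}_r$.
\end{itemize}
\end{defn}

By \cite[\S5]{Yam}, the pair $(\sfr_-,\sfr_0)$ attached to a proper parabolic subalgebra of a simple Lie algebra is of type (H), except for the stabilizer of a line in the standard representation of $\mathfrak{sl}_{r+1}$ or $\mathfrak{sp}_{2r+2}$. These exceptions give (G) and (C). Thus the direct sums of elementary pairs are exactly the pairs formed by the nilradical and the Levi factor of a parabolic subalgebra which contains no simple ideal.

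\begin{exa}
The \emph{standard structure} on $S/P$ is given by $D=S\times_P(\sfr^{-1}/\pfr)$ and $\Gcal_0=S/P_+$. Its type is $(\sfr_-,\sfr_0)$. A structure of type (C) is the same as a contact structure, and a structure of type (G) is the trivial structure. Structures on $X_1$ and $X_2$ induce a \emph{product structure} on $X_1\times X_2$, whose type is the direct sum of their types.
\end{exa}

\subsection{Statement of Main Theorems}

\begin{theorem}\label{main: type}
Let $X$ be a compact complex manifold of dimension $n$ with $c_1(X)^n\neq0$. Then the type of every reductive structure on $X$ is a direct sum of elementary pairs.
\end{theorem}

\begin{theorem}\label{main: product}
Let $X$ be a projective rationally connected manifold of dimension $n$ with $c_1(X)^n\neq0$. Then every reductive structure on $X$ is a product of structures of elementary type on manifolds $X_1,\dots,X_r$. Moreover:
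\begin{enumerate}
\item A factor of type \textup{(H)} is $S/P$ with its standard structure.
\item A factor of type \textup{(C)} is an adjoint variety with its contact structure, or is isomorphic to some $\PP(T^*Y)$. If $X$ is Fano, it is an adjoint variety.
\end{enumerate}
\end{theorem}

For the last theorem, fix an ample divisor $H$ and put $\deg\mathcal F=c_1(\mathcal F)\cdot H^{n-1}$. Write $\mu$ for the slope, and $\mu_{\min}$ for the least slope of a nonzero torsion-free quotient. Let $D\subset TX$ be a saturated subsheaf. Put $T^0=0$ and $T^{-1}=D$, and let $T^{-i-1}$ be the saturation of $T^{-i}+[D,T^{-i}]$. We call $D$ \emph{bracket generating} if $T^{-k}=TX$ for some $k$, and then define
\[
h(D)=\sum_{i\ge1} i\cdot\operatorname{rank}(T^{-i}/T^{-i+1}).
\]

\begin{theorem}\label{main: inequality}
Let $X$ be a Fano manifold and $D\subsetneq TX$ a bracket generating saturated subsheaf. Then
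\[
h(D)\cdot\mu_{\min}(D)\le\deg(-K_X).
\]
If $D$ is stable, then equality holds if and only if $X\simeq S/P$ with $S$ simple and $P$ maximal, and $D$ is the distribution of the standard structure.
\end{theorem}

These theorems are proved in Sections \ref{sec: symbol}, \ref{sec: proof} and \ref{sec: stable}, respectively.

\section{Symbols and Structure Groups}\label{sec: symbol}

For a reductive pair $(\mfr,\gfr_0)$, define $\chi(A)=\tr(A|_\mfr)$ for $A\in\gfr_0$, and
\[
V^0=\{v\in V:\chi([\xi,v])=0\text{ for all }\xi\in\gfr_1\}.
\]
The pairing $(\xi,v)\mapsto\chi([\xi,v])$ is $G_0$-invariant, so $V^0$ is a $G_0$-submodule. We call the pair \emph{nondegenerate} if $V^0=0$. Theorem \ref{main: type} follows from Propositions \ref{prop: atiyah} and \ref{prop: nondegenerate} below.

\subsection{The First Chern Class}

\begin{proposition}\label{prop: atiyah}
Let $X$ be an $n$-fold with a reductive structure of type $(\mfr,\gfr_0)$.
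\begin{enumerate}
\item If $X$ is compact and $c_1(X)^n\neq0$, then the pair is nondegenerate.
\item If $\gfr_1=0$, then $\det TX$ has a connection.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hfr=\mfr\oplus\gfr_0$. Since $G_0$ is reductive, the image of $\partial$ in $C^2(\mfr,\hfr)$ has a graded $G_0$-stable complement $N$. Call an $\hfr$-gauge \emph{normal} if $\kappa$ takes values in $N$. By Lemma \ref{lem: variation} we can correct $\kappa_1,\kappa_2,\dots$ in turn, so normal gauges exist locally.

If $\omega$ is a normal gauge for $u$ and $g$ is a $G_0$-valued function, then $\Ad(g^{-1})\omega+g^{-1}dg$ is a normal gauge for $ug$. Hence the $\gfr_0$-component of a normal gauge defines a local connection on $\Gcal_0$. Its image under $\chi$ defines a local connection on $\det\gr TX=\det TX$.

Let $\omega$ and $\omega+\varphi\circ\theta$ be normal gauges for the same $u$, with $\varphi$ of homogeneity $\ge\ell$. By Lemma \ref{lem: variation}, $\partial\varphi_\ell$ lies in $N\cap\im\partial=0$. Thus $\varphi_\ell$ takes values in $\gfr_\ell$. If $\gfr_1=0$, it follows inductively that $\varphi=0$, and the local connections glue. This proves the second statement.

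In general, the two connections on $\det TX$ differ on a vector $v\in D$ by $\chi([\varphi_1,\theta(v)])$. So they agree along the subbundle $D^0\subset D$ associated to $V^0$. Therefore the Atiyah class of $\det TX$ in $H^1(X,\Omega^1_X)$ comes from $H^1(X,\mathcal A)$, where $\mathcal A\subset\Omega^1_X$ is the annihilator of $D^0$. Its $n$th power comes from $H^n(X,\bigwedge^n\mathcal A)$, which is zero if $V^0\neq0$. The integral of this power is a nonzero constant times $c_1(X)^n$, and the first statement follows.
\end{proof}

\subsection{Nondegenerate Pairs}

\begin{lemma}\label{lem: finite}
Suppose that $(\mfr,\gfr_0)$ is of finite type, and let $\rfr$ be the radical of $\gfr$.
\begin{enumerate}
\item $[\gfr_1,\rfr_{-1}]=0$. In particular $\rfr_{-1}\subset V^0$.
\item If $\rfr_{-1}=0$, then $\gfr$ is semisimple and the pair is a direct sum of pairs of type \textup{(H)}.
\end{enumerate}
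\end{lemma}

\begin{proof}
The radical is graded, and elements of $[\gfr,\rfr]$ act nilpotently on $\gfr$. Thus $[\gfr,\rfr]\cap\gfr_0$ is an ideal of $\gfr_0$ acting nilpotently on $V$. It is zero because $V$ is a faithful completely reducible module. This gives the first statement.

Suppose that $\rfr_{-1}=0$. From $[\rfr_i,V]\subset\rfr_{i-1}$ we get $\rfr_i=0$ for all $i\ge0$. The grading of the semisimple algebra $\gfr/\rfr$ is given by an element $E\in(\gfr/\rfr)_0=\gfr_0$. It acts by $-1$ on $V$, hence by $-i$ on $\mfr_{-i}$. So its trace on $\rfr\subset\mfr$ is negative unless $\rfr=0$. But $\gfr=[\gfr,\gfr]+\rfr$ and $\rfr_0=0$, so $E\in[\gfr,\gfr]$ and this trace is zero. Hence $\gfr$ is semisimple.

Its simple ideals are graded, and none lies in $\gfr_0$ since $\gfr_0$ acts faithfully on $V$. Let $\sfr$ be one of them. A cocycle $\sfr_-\to\sfr$ of positive homogeneity extends by zero to a cocycle $\mfr\to\gfr$. It is therefore given by an element of $\gfr$, hence by an element of $\sfr$. So $\sfr$ is the prolongation of $(\sfr_-,\sfr_0)$.
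\end{proof}

\begin{lemma}\label{lem: infinite}
Suppose that $(\mfr,\gfr_0)$ is of infinite type. Then there are a $G_0$-stable decomposition $V=W\oplus V'$ and an ideal $\afr\subset\gfr_0$ such that:
\begin{enumerate}
\item $\afr$ acts trivially on $V'$ and on $\mfr_{-i}$ for $i\ge2$;
\item either $\dim W=1$ and $\afr=\mathfrak{gl}(W)$, or $\dim W\ge2$ and $\afr$ is $\mathfrak{sl}(W)$ or $\mathfrak{sp}(W)$;
\item $[W,V']=0$ and $[W,\mfr_{-2}]=0$;
\item either $[W,W]=0$, or $\afr=\mathfrak{sp}(W)$ and $W\oplus[W,W]$ is a Heisenberg algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements in Theorem \ref{thm: rank one}(1) form a nonempty closed $G_0$-stable subset of $\PP(\gfr_0)$. This subset has a point $[A]$ fixed by a Borel subgroup. So $A$ is either central or a highest root vector of a simple ideal. Let $\afr$ be the ideal generated by $A$. It acts trivially on $\mfr_{-i}$ for $i\ge2$.

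If $A$ is central, then it is semisimple, so it is a multiple of a projection onto a line $W$. If $\afr$ is simple, then $A$ acts nontrivially on each nontrivial irreducible $\afr$-module. Since $A$ has rank one, $V$ has exactly one such summand $W$, and Theorem \ref{thm: rank one}(2) applies. In both cases put $V'=V^\afr$. This gives (1) and (2).

The $\afr$-modules $W\otimes V'$ and $W\otimes\mfr_{-2}$ have no trivial quotient, which gives (3). The components of the bracket $\bigwedge^2W\to\mfr_{-2}$ are $\afr$-invariant skew forms, which gives (4).
\end{proof}

\begin{proposition}\label{prop: nondegenerate}
A nondegenerate reductive pair is a direct sum of elementary pairs.
\end{proposition}

\begin{proof}
We use induction on $\dim V$. By Lemma \ref{lem: finite} we may assume that the pair is of infinite type. Take $W$, $V'$ and $\afr$ as in Lemma \ref{lem: infinite}. Let $\mfr^W=W\oplus[W,W]$, and let $\mfr'$ be the subalgebra generated by $V'$. These subalgebras commute and span $\mfr$. Let $\bfr\supset\afr$ be the ideal of elements of $\gfr_0$ which vanish on $V'$, and let $z$ be the projection of $V$ onto $W$.

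\smallskip
\emph{Step 1: $z\in\bfr$, and $(\mfr^W,\bfr)$ is of type \textup{(C)} or \textup{(G)}.}
This is clear if $\dim W=1$, so let $\afr$ be simple. The centralizer of $\afr$ in $\gfr_0$ acts on $W$ by scalars. Hence $\bfr\subset\afr\oplus\CC z$.

By nondegeneracy there are $\xi\in\gfr_1$ and $w_0\in W$ with $\chi([\xi,w_0])\neq0$. As the pairing is $\afr$-invariant, we may take $\xi$ in the $W^*$-isotypic component of the $\afr$-module $\gfr_1$. Then $[\xi,V']$ lies in the $W^*$-isotypic component of $\gfr_0$. This component is zero, because $\gfr_0$ is the sum of the adjoint module and a trivial module. So for $w\in W$ and $v\in V'$,
\[
[[\xi,w],v]=[\xi,[w,v]]-[w,[\xi,v]]=0.
\]
Thus $[\xi,W]\subset\bfr$. Since $\chi$ vanishes on $\afr$ but not on $[\xi,w_0]$, we get $\bfr=\afr\oplus\CC z$.

It remains to exclude the case where $[W,W]=0$, $\afr=\mathfrak{sp}(W,\sigma)$ and $\dim W\ge4$. Write $\xi_w=[\xi,w]\in\mathfrak{csp}(W)$. Then $\xi_xy=\xi_yx$ for $x,y\in W$, and
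\[
\sigma(\xi_wx,y)+\sigma(x,\xi_wy)=\lambda(w)\sigma(x,y)
\]
for a linear form $\lambda$ with $\lambda(w_0)\neq0$. The cyclic sum of the left side over $w,x,y$ is zero. So $\lambda\wedge\sigma=0$, which is impossible for $\dim W\ge4$.

\smallskip
\emph{Step 2: the pair splits.}
The derivation $z$ has eigenvalues in $\{1,2\}$ on $\mfr^W$ and vanishes on $\mfr'$. Hence $\mfr=\mfr^W\oplus\mfr'$. The image of $\gfr_0$ in $\mathfrak{gl}(W)$ is that of $\bfr$. So $\gfr_0=\bfr\oplus\gfr_0'$, where $\gfr_0'$ is the kernel of the action on $W$. Therefore $(\mfr,\gfr_0)$ is the direct sum of $(\mfr^W,\bfr)$ and the reductive pair $(\mfr',\gfr'_0)$.

\smallskip
\emph{Step 3: $(\mfr',\gfr_0')$ is nondegenerate.}
Let $0\neq v\in V'$, and choose $\xi\in\gfr_1$ with $\chi([\xi,v])\neq0$. Since $z$ is semisimple and $[z,v]=0$, we may assume that $[z,\xi]=0$. As $z$ is central in $\gfr_0$, comparison of eigenvalues gives $[\xi,W]=0$ and $[\xi,\mfr']\subset\mfr'\oplus\gfr_0$. For $v'\in V'$ and $w\in W$, the Jacobi identity now gives $[[\xi,v'],w]=0$. So $[\xi,V']\subset\gfr_0'$, and $\xi$ restricts to an element of the first prolongation of $(\mfr',\gfr_0')$. On $\gfr_0'$, the trace on $\mfr'$ equals $\chi$. Hence $v$ is not in the kernel of the pairing for $(\mfr',\gfr_0')$, and the induction hypothesis applies.
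\end{proof}

\section{The Product Decomposition}\label{sec: proof}

In this section we prove Theorem \ref{main: product}. A direct sum decomposition of the type splits $D$ and $\gr TX$. The difficulty is that it gives no splitting of $TX$ itself, and no control of the lower order terms of the brackets.

\subsection{Structures on Products}

\begin{lemma}\label{lem: product}
Let $X=X_1\times X_2$ be compact, with a reductive structure of type $(\mfr^1,\gfr_0^1)\oplus(\mfr^2,\gfr_0^2)$. Let $T_a\subset TX$ be the pullback of $TX_a$, with the induced filtration. If $\gr T_a$ is the subbundle of $\gr TX$ associated to $\mfr^a$ for $a=1,2$, then the structure is a product.
\end{lemma}

\begin{proof}
Put $D_a=D\cap T_a$. Then $D=D_1\oplus D_2$, and the iterated brackets of $D_a$ span $T_a$. Since $[\mfr^1,\mfr^2]=0$, we have $[D_1,D_2]\subset D$.

The bundle $T_2$ has a natural flat connection along $T_1$, given by the $T_2$-component of the Lie bracket. The subbundle $D_2$ is parallel along $D_1$. By flatness it is parallel along all iterated brackets of $D_1$, that is, along $T_1$. So $D_2$ is pulled back from $X_2$. Likewise $D_1$ is pulled back from $X_1$.

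We have $G_0=G_0^1\times G_0^2$, so $\Gcal_0$ is the fiber product of two principal bundles. The second is a reduction to $G_0^2$ of the pullback of the graded frame bundle of $(X_2,D_2)$. Over $X_1\times\{x_2\}$ it is given by a holomorphic map $X_1\to\Aut(\mfr^2)/G_0^2$. The target is affine because $G_0^2$ is reductive, so the map is constant. Thus the second bundle is pulled back from $X_2$, and similarly the first is pulled back from $X_1$.
\end{proof}

\subsection{A Connection for One Simple Factor}\label{subsec: connection}

Let $X$ be any complex manifold with a reductive structure of type
\begin{equation}\tag{A}\label{A}
(\sfr_-,\sfr_0)\oplus(\nfr,\gfr_0'),\quad\text{with $(\sfr_-,\sfr_0)$ of type (H) and }\operatorname{depth}\nfr\le k:=\operatorname{depth}\sfr_-.
\end{equation}
The second pair may be zero, and it may be of infinite type. We have $G_0=S_0\times G_0'$.

We use gauges for the Lie algebra $\hfr=\sfr\oplus\nfr$, and write them as pairs $(\omega,\eta)$, where $\omega$ is $\sfr$-valued and $\eta$ is $\nfr$-valued. A gauge splits the tangent bundle locally as $E\oplus F$, where
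\[
E=\ker\eta=\theta^{-1}(\sfr_-),\qquad F=\ker(\omega\bmod\pfr)=\theta^{-1}(\nfr).
\]
We consider only three components of its curvature:
\begin{align*}
\kappa^1&\in C^2(\sfr_-,\sfr),&&\text{the $\sfr$-component on $E\times E$};\\
\kappa^2&\in\nfr^*\otimes C^1(\sfr_-,\sfr),&&\text{the $\sfr$-component on $E\times F$};\\
\kappa^3&\in C^2(\sfr_-,\nfr),&&\text{the $\nfr$-component on $E\times E$}.
\end{align*}
Here $\nfr$ is a trivial $\sfr$-module. Note that $\kappa^3$ is the Levi form $(A,B)\mapsto-\eta([A,B])$ of $E$. We call the gauge \emph{adapted} if $\partial^*\kappa^j=0$ for $j=1,2,3$.

This condition is preserved by two operations.
\begin{enumerate}
\item[(i)] Replace $\eta$ by another form with the same kernel, keeping the pair a gauge. This changes $\kappa^2$ and $\kappa^3$ only by a linear automorphism of $\nfr$.
\item[(ii)] Replace $\omega$ by $\omega^b=\Ad(b^{-1})\omega+b^{-1}db$ for a $P$-valued function $b$. The result is a gauge for $ub_0$, where $b_0$ is the $S_0$-component of $b$. The bundles $E$ and $F$ do not change, and each $\kappa^j$ is transformed by $b^{-1}$. Since $\partial^*$ is $P$-equivariant, the gauge remains adapted.
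\end{enumerate}

\begin{proposition}\label{prop: adapted}
Adapted gauges exist locally. If $(\omega,\eta)$ and $(\omega',\eta')$ are adapted gauges for the same $u$, then $\ker\eta=\ker\eta'$, and $\omega'=\omega^b$ for a unique $P_+$-valued function $b$.
\end{proposition}

\begin{proof}
A cochain $\psi\in C^1(\mfr,\hfr)$ has four components
\[
\psi^1:\sfr_-\to\sfr,\qquad\psi^2:\nfr\to\sfr,\qquad\psi^3:\sfr_-\to\nfr,\qquad\psi^4:\nfr\to\nfr.
\]
We regard $\psi^2$ as an element of $\nfr^*\otimes C^0(\sfr_-,\sfr)$. Since $[\sfr,\nfr]=0$, the three components of $\partial\psi$ considered above are $\partial\psi^1$, $\partial\psi^2$ and $\partial\psi^3$, where now $\partial$ is the differential for $\sfr_-$.

By Lemma \ref{lem: variation} and Theorem \ref{thm: Kostant}, we can therefore move the components of homogeneity $\ell$ of all three $\kappa^j$ into $\ker\partial^*$, without changing the components of lower homogeneity. Doing this for $\ell=1,2,\dots$ proves existence.

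Now let two adapted gauges for $u$ differ by $\varphi\circ\theta$, with $\varphi$ of homogeneity $\ge\ell\ge1$, and put $\psi=\varphi_\ell$. Replacing $\eta'$ by $(1-\psi^4)\eta'$, we may assume that $\psi^4=0$. By Lemma \ref{lem: variation}, $\partial\psi^j\in\im\partial\cap\ker\partial^*=0$ for $j=1,2,3$. We examine these equations in turn.
\begin{itemize}
\item The map $\psi^3$ vanishes on $[\sfr_-,\sfr_-]$ and sends $\sfr_{-1}$ to $\nfr_{\ell-1}=0$. So $\psi^3=0$.
\item The values of $\psi^2$ centralize $\sfr_-$, so they lie in $\sfr_{-k}$. But $\psi^2(\nfr_{-i})\subset\sfr_{\ell-i}$, and $\ell-i>-k$ by (\ref{A}). So $\psi^2=0$.
\item Since $\sfr$ is the prolongation of $(\sfr_-,\sfr_0)$, we have $\psi^1=\partial Z$ for a unique $\sfr_\ell$-valued function $Z$.
\end{itemize}
Up to terms of homogeneity $\ge\ell+1$, passing from $\omega$ to $\omega^{\exp Z}$ adds $\partial Z$ on $E$ and nothing on $F$. After this change, the two gauges differ in homogeneity $\ge\ell+1$. After finitely many steps they coincide, so $\ker\eta=\ker\eta'$ and $\omega'=\omega^b$.

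Finally, suppose that $\omega^b=\omega$ with $b=\exp Z\in P_+$. By the same computation, the lowest component of $Z$ centralizes $\sfr_-$. It has positive degree, so it vanishes. Hence $b=1$, which proves uniqueness.
\end{proof}

Choose adapted gauges $(\omega_\alpha,\eta_\alpha)$ for local sections $u_\alpha$ on an open cover of $X$. By Proposition \ref{prop: adapted}, the kernels of the $\eta_\alpha$ define a global subbundle $E\subset TX$. Moreover $\omega_\beta=\omega_\alpha^{b_{\alpha\beta}}$ for unique $P$-valued functions $b_{\alpha\beta}$ lifting the $S_0$-components of the transition functions of $\Gcal_0$. By uniqueness they form a cocycle. So they define a principal $P$-bundle $\Gcal$, and the $\omega_\alpha$ define a connection on $\Gcal\times_PS$.

\begin{coro}\label{cor: developing}
Let $X$ be the complement of a closed subset of codimension $\ge2$ in a projective rationally connected manifold, with a structure of type \textup{(\ref{A})}. Then there is a submersion $f:X\to S/P$ with $TX=E\oplus\ker df$. The graded bundles of $E$ and $\ker df$ are those associated to $\sfr_-$ and $\nfr$. The isomorphism $E\simeq f^*T(S/P)$ identifies the filtration and the $S_0$-reduction with those of the standard structure.
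\end{coro}

\begin{proof}
The connection is flat by Lemma \ref{lem: flat}, and $X$ is simply connected. So there are maps $\sigma_\alpha$ to $S$ with $\omega_\alpha=\sigma_\alpha^{-1}d\sigma_\alpha$ and $\sigma_\beta=\sigma_\alpha b_{\alpha\beta}$. They define $f=\sigma_\alpha P$. In the frame $\sigma_\alpha$, the differential $df$ is $\omega_\alpha\bmod\pfr$. All the statements now follow from the definition of a gauge.
\end{proof}

\begin{proposition}\label{prop: split off}
Let $X$ be a projective rationally connected manifold with a structure of type \textup{(\ref{A})}. Then $X\simeq S/P\times X'$, and the structure is the product of the standard structure and a structure of type $(\nfr,\gfr_0')$ on $X'$.
\end{proposition}

\begin{proof}
Take $f$ as in Corollary \ref{cor: developing}, and put $F=\ker df$. We first show that $E$ is integrable. Given $x\in X$, choose $c:\PP^1\to S/P$ passing through $f(x)$ with $c^*T(S/P)$ ample. On the pullback of $X$ by $c$, the bundle $E$ induces a foliation by curves transverse to the compact fibers. Since $\PP^1$ is simply connected, this foliation trivializes the family. Thus $c$ lifts to a curve $\tilde c$ through $x$ such that $\tilde c^*F$ is trivial and $\tilde c^*E$ is ample. The Levi form $\bigwedge^2E\to TX/E\simeq F$ must vanish along $\tilde c$, and in particular at $x$.

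So $E$ is a flat connection on the proper submersion $f$. As $S/P$ is simply connected, $X\simeq S/P\times X'$, with $E$ and $F$ tangent to the factors. We conclude by Lemma \ref{lem: product} and Corollary \ref{cor: developing}.
\end{proof}

\subsection{The Remaining Factors}

\begin{proof}[Proof of Theorem \ref{main: product}]
By Theorem \ref{main: type}, the type is a direct sum of elementary pairs $(\mfr^j,\gfr_0^j)$. We prove the conclusion for every structure of such a type on a projective rationally connected manifold, by induction on the number of summands. If there is only one summand, apply Proposition \ref{prop: split off} with $\nfr=0$ for type (H), and Theorem \ref{thm: contact} for type (C). There is nothing to prove for type (G).

Suppose that some summand of type (H) has depth $\ge2$, and choose one of largest depth. Pairs of types (C) and (G) have depth $\le2$, so (\ref{A}) holds. By Proposition \ref{prop: split off} this summand splits off, and the induction hypothesis applies to $X'$.

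Otherwise every summand is abelian or of type (C). Write $D=\bigoplus D_j$ accordingly. If $\mfr^j$ is abelian, put $T_j=D_j$. If it is of type (C), then $\bigwedge^2\mfr^j_{-1}$ contains a $G_0$-stable line which the bracket maps isomorphically onto $\mfr^j_{-2}$. Let $L_j\subset\bigwedge^2D_j$ be the associated line bundle. The Lie bracket induces an $\Ocal_X$-linear map $L_j\to TX/D_j$. Its composite with the projection to $TX/D$ is an isomorphism onto the line bundle associated to $\mfr^j_{-2}$. Let $T_j\supset D_j$ be the preimage in $TX$ of the image of $L_j$ in $TX/D_j$.

In both cases $T_j$ is a subbundle, and $\gr T_j$ is associated to $\mfr^j$. Hence $TX=\bigoplus T_j$. Apply Theorem \ref{thm: split} to $T_1$ and $\bigoplus_{j>1}T_j$. By Lemma \ref{lem: product} the structure is a product, and we conclude by induction.

Finally, if $X$ is Fano, then so are all its factors. In that case the contact factors are adjoint varieties by Theorem \ref{thm: contact}(2).
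\end{proof}

\section{Applications}\label{sec: appl}

The first consequence is one characterization that applies to rational homogeneous spaces of every Dynkin type and every Picard number.

\begin{coro}
Let $X$ be a Fano manifold which is neither a nontrivial product nor a projective space. Then $X$ is rational homogeneous if and only if it carries a nontrivial reductive structure.
\end{coro}

\begin{proof}
The standard structure on $S/P$ is nontrivial unless $S/P$ is a projective space. Conversely, by Theorem \ref{main: product} a nontrivial structure on $X$ has a single factor, of type (H) or (C).
\end{proof}

Next we remove irreducibility from the theorem of Hwang and Mok, in the Fano case.

\begin{coro}
Suppose that the frame bundle of a Fano $n$-fold $X$ reduces to a connected reductive subgroup $G\subset GL_n$. Then $X=\prod X_j$, $G=\prod G_j$ and the reduction is a product. For each $j$, either $G_j=GL_{\dim X_j}$, or $X_j$ is an irreducible Hermitian symmetric space of rank $\ge2$ with its standard structure.
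\end{coro}

\begin{proof}
This is Theorem \ref{main: product} in depth one. There are no summands of type (C), and those of type (H) correspond to the Hermitian symmetric spaces in the statement.
\end{proof}

\begin{coro}
A Fano manifold with a reductive structure of finite type is a rational homogeneous space $S/P$ with $S$ semisimple, and the structure is the standard one.
\end{coro}

\begin{proof}
Pairs of types (C) and (G) are of infinite type, and the prolongation of a direct sum contains the prolongations of the summands. So only type (H) occurs in Theorem \ref{main: product}.
\end{proof}

\begin{exa}\label{ex: nonreductive}
The blow-up $X$ of $\PP^4$ at a point is a Fano manifold, and it is a $\PP^1$-bundle over $\PP^3$. The preimage of a contact distribution on $\PP^3$ is a bracket generating subbundle of $TX$. Its symbol is constant, equal to the direct sum of $\CC$ and the three-dimensional Heisenberg algebra. The automorphism group of this symbol is not reductive, and $X$ is neither homogeneous nor a product.
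\end{exa}

\begin{rmk}
The hypothesis $c_1(X)^n\neq0$ enters only through Proposition \ref{prop: atiyah}. It holds, for instance, whenever $-K_X$ is nef and big. We do not know whether Theorem \ref{main: product} holds for all projective rationally connected manifolds.
\end{rmk}

\section{Stable Distributions}\label{sec: stable}

Finally we prove Theorem \ref{main: inequality}. Here the distribution may be singular and its symbol may vary. In the case of equality, a reductive structure is produced by the Kobayashi--Hitchin correspondence. We use the following form of it, due to Bando and Siu \cite{BS}. A stable reflexive sheaf has an admissible Hermitian--Einstein metric on its locally free locus. The reflexive hulls of its tensor powers are polystable, and their holomorphic endomorphisms are parallel for the induced Chern connections.

\begin{proof}[Proof of Theorem \ref{main: inequality}]
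Put $Q_i=T^{-i}/T^{-i+1}$, and let $r_i$ be its rank. Iterated brackets define generically surjective $\Ocal_X$-linear maps $\beta_i:D^{\otimes i}\to Q_i$. Modulo torsion, $\mu_{\min}(D^{\otimes i})=i\,\mu_{\min}(D)$. Therefore
\[
\deg Q_i\ge\deg(\im\beta_i)\ge i\,r_i\,\mu_{\min}(D).
\]
Summing over $i$ gives the inequality.

Suppose that $D$ is the standard distribution on $S/P$ with $P$ maximal. It is an irreducible homogeneous bundle, so it is stable \cite{Ram,Ume}. The character group of $S_0$ has rank one. Hence the degree of the homogeneous bundle associated to an $S_0$-module is a fixed multiple of the trace of the grading element. This gives $\mu(Q_i)=i\,\mu(D)$, and equality holds.

Conversely, assume that $D$ is stable and that equality holds. Then each $\beta_i$ is surjective in codimension one, and $\mu(Q_i)=i\,\mu(D)$ whenever $Q_i\neq0$. Choose an open set $U\subset X$, with complement of codimension $\ge2$, on which all $Q_i$ are locally free and all $\beta_i$ are surjective.

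The sheaf $D$ is reflexive. If $\ker\beta_i|_U$ is nonzero, it extends to a saturated subsheaf of the polystable sheaf $(D^{\otimes i})^{**}$ with the same slope. It is thus a direct summand, and so it is parallel. These kernels determine the Lie algebra $\gr T_xX$ as a quotient of the free Lie algebra on $D_x$. Hence parallel transport in $D|_U$ induces isomorphisms of symbols, and the symbol $\mfr$ is constant on $U$.

Since $U$ is simply connected, the holonomy group lies in the identity component $G_0$ of $\Aut(\mfr)$. It acts irreducibly on $V$. Otherwise there would be a nontrivial parallel projector on $D|_U$, and this would extend to an endomorphism of the stable sheaf $D$. So $G_0$ is faithful and irreducible on $V$, hence reductive. As $U$ is simply connected, the graded frame bundle reduces to $G_0$. We obtain a reductive structure on $U$, of depth $\ge2$ since $D\neq TX$. There are two cases.

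\smallskip
\emph{The pair is of infinite type.}
In Lemma \ref{lem: infinite} we must have $W=V$. So $\mfr$ is a Heisenberg algebra, say of dimension $2r+1$. The sheaf $D$ is the kernel of a $1$-form $\vartheta$ on $X$ with values in the line bundle $L=(TX/D)^{**}$. The section $\vartheta\wedge(d\vartheta)^r$ of $K_X\otimes L^{r+1}$ has no zero on $U$, hence no zero on $X$. So $D$ is a contact structure, and $X$ is an adjoint variety by Theorem \ref{thm: contact}. In type $A$ the contact distribution is decomposable, so this type is excluded by stability. In the other types $P$ is maximal and $D$ is the standard distribution.

\smallskip
\emph{The pair is of finite type.}
By irreducibility, $\rfr_{-1}$ is $V$ or $0$. If $\rfr_{-1}=V$, then $\gfr_1=0$ by Lemma \ref{lem: finite}(1). By Proposition \ref{prop: atiyah}(2), $\det TX$ then has a connection on $U$. This is impossible, since $U$ contains a complete curve and $-K_X$ is ample.

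So $\rfr_{-1}=0$. By Lemma \ref{lem: finite}(2) and irreducibility, the pair is of type (H) with $P$ maximal. Corollary \ref{cor: developing} gives a local biholomorphism $f:U\to S/P$ which carries $D$ to the standard distribution. Pull back the vector fields in $\sfr$ by $f$. They preserve $D$ and extend to $X$ by Hartogs' theorem. They generate a connected semisimple algebraic subgroup of $\Aut(X)$, isogenous to $S$. The orbit of a point of $U$ under this group is open, and the stabilizer is parabolic. Hence the orbit is projective and equals $X$. Thus $X\simeq S/P$, and $D$ is the standard distribution.
\end{proof}

\begin{rmk}
Stability cannot be weakened to semistability. A skew form of corank one on $\CC^{2r+1}$, $r\ge2$, defines a distribution $D$ of corank one on $\PP^{2r}$ with one singular point. On a hyperplane missing this point, $D$ is an extension of the contact distribution of $\PP^{2r-1}$ by $\Ocal(1)$. Hence $D$ is semistable of slope $1$. Equality holds, since $h(D)=2r+1=\deg(-K_{\PP^{2r}})$, but $D$ is not homogeneous.
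\end{rmk}

\end{document}
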